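# Hilbert modular forms of partial weight one: the de Rham property, classicality and modularity lifting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $p$-adic Galois representation of a Hilbert eigenform of partial weight one is de Rham, for every totally real field, prime $p$ and level, and that it satisfies semisimplified local–global compatibility at $p$. Conversely, a partially classical finite slope eigensystem of partial weight one is classical when it is Hodge–Tate, outside one degenerate local case. We deduce a modularity lifting theorem in partial weight one, and new cases of local–global compatibility away from $p$.

## 1. Introduction

Let $F$ be totally real, let $p$ be a prime, and fix $\overline{\mathbb Q}_p\cong\mathbb C$. We write $\tau\mid v$ if the embedding $\tau$ of $F$ induces the place $v\mid p$. A *weight* is a pair $(k,w)$ with $k_\tau\ge1$ and $k_\tau\equiv w \bmod 2$. Put
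$$T=\{\tau:k_\tau=1\},\qquad J=\{\tau:k_\tau\ge 2\},\qquad h_\tau=\tfrac12(w+2-k_\tau),$$
and let $\mathcal P$ be the set of places induced by elements of $T$. The weight is *regular* if $T=\emptyset$. We speak of *partial weight one* if $T$ and $J$ are both nonempty.

An *eigenform* $\pi$ is a cuspidal representation of $\mathrm{GL}_2(\mathbb A_F)$ generated by a holomorphic form of some weight $(k,w)$. It has an irreducible Galois representation $\rho_\pi:G_F\to \mathrm{GL}_2(\overline{\mathbb Q}_p)$. The cyclotomic character $\chi$ has Hodge–Tate weight $-1$ and Sen weight $+1$. We normalize $\rho_\pi$ and the local Langlands correspondence so that, in regular weight, the Hodge–Tate weights at $\tau$ are $h_\tau$ and $h_\tau+k_\tau-1$, and
$$\mathrm{WD}(\rho_\pi|_{G_v})^{F\text{-ss}}\cong \mathrm{rec}(\pi_v).\tag{LG}$$

### Previous results

In regular weight, the de Rham property and (LG) are due to Carayol, Taylor, Blasius–Rogawski, Saito, Kisin, T. Liu and Skinner; see [Sk]. If $J=\emptyset$, then $\rho_\pi$ is a twist of an Artin representation (Deligne–Serre, Rogawski–Tunnell). Modularity lifting in that case is due to Buzzard–Taylor [BT] and many successors, in particular [PS, Sa].

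In partial weight one there are non-CM eigenforms, some with Steinberg components [MS], and no general construction of motives is known. Jarvis [Ja1] constructed $\rho_\pi$ by congruences. For $v\nmid p$ he proved (LG) up to semisimplification, and hence (LG) unless $\pi_v$ is special. Newton [Ne1] treated special $\pi_v$, assuming that $p$ is unramified in $F$, that $\pi$ is unramified with distinct Satake parameters above $p$, and that $\bar\rho_\pi$ is irreducible. For $v\mid p$, interpolation of crystalline periods [Ki] gives the de Rham property when $\pi_v$ is a principal series with distinct characters (see [Ne1, §1] and [BP]). For special $\pi_v$ it supplies only one period.

The implication "de Rham implies classical" is known in weight one over $\mathbb Q$ by Pan [Pa], and in all regular Hilbert weights by Jiang [Ji1, Ji2]. Ding [Di] and Hsu [Hs] studied whether partial classicality corresponds to the partial de Rham property. Dimitrov–Hsu [DH] constructed eigenvarieties of partially classical forms, with partial weight one in view.

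### New results

**Theorem A.** *Let $\pi$ be any eigenform, of weight $(k,w)$, and let $v\mid p$. Then $\rho_\pi|_{G_v}$ is de Rham, with Hodge–Tate weights $h_\tau$ and $h_\tau+k_\tau-1$, and*
$$\mathrm{WD}(\rho_\pi|_{G_v})^{\rm ss}\cong\mathrm{rec}(\pi_v)^{\rm ss}.$$
*In particular (LG) holds at $v$ if $\pi_v$ is not special, and $\rho_\pi|_{G_v}$ is crystalline if $\pi_v$ is unramified.*

A *refinement* of $\pi_v$ is a character $\psi$ of $F_v^\times$ that is a subrepresentation of $\mathrm{rec}(\pi_v)$. Its *slope* is the valuation of $\psi(p)p^{-\sum_{\tau\mid v}h_\tau}$.

**Definition.** Let $(k,w)$ be of partial weight one. A continuous $\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_p)$ is *$J$-classical of finite slope and weight $(k,w)$* if there are regular eigenforms $\pi_n$, of weights $(k^{(n)},w)$ and bounded conductor, such that:

1. $k^{(n)}_\tau=k_\tau$ for $\tau\in J$, and $k_\tau^{(n)}\to1$ $p$-adically for $\tau\in T$;
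2. for $v\in\mathcal P$, the $\pi_{n,v}$ have refinements of bounded slope;
3. for almost all $\mathfrak q$, $\rho$ is unramified at $\mathfrak q$ and $\operatorname{tr}\rho_{\pi_n}(\mathrm{Frob}_{\mathfrak q})\to\operatorname{tr}\rho(\mathrm{Frob}_{\mathfrak q})$.

These are the weight $(k,w)$ points of the partial eigenvarieties of §3. We call $\rho$ *scalar at $v\mid p$* if $\rho|_{G_v}$ is de Rham with Weil–Deligne representation of the form $\psi\oplus\psi$.

**Theorem B.** *Let $\rho$ be irreducible and $J$-classical of finite slope and weight $(k,w)$. Suppose that $\rho$ is not scalar at any $v\in\mathcal P$. Then $\rho$ comes from an eigenform of weight $(k,w)$ if and only if it is Hodge–Tate.*

**Theorem C.** *Let $p\ge7$, and let $\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_p)$ be continuous and unramified almost everywhere. Suppose that:*

1. *$\bar\rho$ is modular, and its restriction to $G_{F(\zeta_p)}$ is irreducible;*
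2. *for each $v\mid p$, $\rho|_{G_v}\cong\begin{pmatrix}\psi_{1,v}&*\\0&\psi_{2,v}\end{pmatrix}$ is Hodge–Tate, with $\psi_{1,v}\ne\psi_{2,v}$;*
3. *$\mathrm{HT}_\tau(\psi_{1,v})\le \mathrm{HT}_\tau(\psi_{2,v})$ for all $v$ and $\tau\mid v$, with strict inequality for at least one embedding of $F$.*

*Then $\rho\cong\rho_\pi$ for an eigenform $\pi$.*

Here $p$ may ramify arbitrarily in $F$, equal and unequal weights may occur at the same place, and $\bar\psi_{1,v}=\bar\psi_{2,v}$ is allowed.

**Theorem D.** *Let $\pi$ have partial weight one, and suppose that $\rho_\pi$ is not scalar at any $v\in\mathcal P$. Then (LG) holds at every finite place not dividing $p$.*

By Theorem A, this hypothesis can fail only if some $\pi_v$, $v\in\mathcal P$, is a principal series with two equal characters. Thus Theorem D covers forms that are Steinberg at $p$, the case that [Ne1] singles out as needing a new idea.

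We do not prove that the monodromy operator is nonzero at a special place *above* $p$. We also leave open the scalar case of Theorems B and D.

### Method

We work on a compact quaternionic Shimura variety with one dimension for each $\tau\in T$. The main step, Theorem 5.1, says that an overconvergent eigenform extends in the direction $\tau$ exactly when its Sen operator at $\tau$ is scalar.

The principle that the Sen operator measures the failure to extend is due to Pan [Pa]. Boxer–Calegari–Gee–Pilloni developed it for $\mathrm{GSp}_4$ [BCGP]. Our new difficulty is to separate several singular directions above one place. We do so by varying the weight and constructing explicit cohomology classes and linear forms, whose Sen weights are distinct as functions on weight space. The Eichler–Shimura map we use follows [AIS, CHJ]. Lemma 4.2 is a finite slope substitute for the plectic action of Jiang–Pan [JP].

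## 2. Geometry

In §§2–5 we assume that $|J|$ is even and positive and that $r=|T|\ge3$. Solvable base change will reduce us to this case. Let $C=\mathbb C_p$. Let $L\subset C$ be a large finite extension of $\mathbb Q_p$, which we enlarge finitely many times.

Take the quaternion algebra over $F$ ramified exactly at $J$. Let $X$ be its Shimura variety of level $K=K^pK_p$, with $K^p$ sufficiently small. It is smooth and proper of dimension $r$. We view it as an adic space over $C$ with a model over $L$. Sheaf cohomology on $X$ is pro-étale.

### 2.1. The period map

Let $X_\infty=\varprojlim_{K_p}X$. We use three known facts.

**(G1)** There is a Hodge–Tate period map $z=(z_\tau):X_\infty\to \mathcal F\ell=(\mathbb P^1)^T$. It is equivariant for $\mathrm{GL}_2(F\otimes\mathbb Q_p)$, which we let act on the left, for $G_L$, and for the Hecke operators away from $p$. An automorphic bundle tensored with $\widehat{\mathcal O}$ is, up to a Tate twist, the pullback of the corresponding equivariant bundle. The twist for $\mathcal O_\tau(2)$ is $(-1)$.

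Write $X_\infty(W)=z^{-1}(W)$. For $K_p$-stable $W$, write $X(W)$ for its image in $X$.

**(G2)** Call an affinoid $W\subset\mathcal F\ell$ *small* if $X_\infty(W)$ is affinoid perfectoid, comes from affinoids at finite level, and has finite level functions as a dense subring. Every point has a small neighbourhood. Translates and rational subsets of small affinoids are small.

**(G3)** Let $\kappa_\tau\in H^1(X,z^*\mathcal O_\tau(-2))$ be the class of the tautological sequence on the factor $\tau$. The classes $\kappa_\tau$ induce an isomorphism $\bigoplus_\tau z^*\mathcal O_\tau(2)\cong\Omega^1_X\otimes\widehat{\mathcal O}(-1)$.

For (G1) and (G2) see [Sc3], [HJ] and [BP, §§4.4–4.5]. Fact (G3) is the computation of the geometric Sen operator in [RC, §5].

For $\gamma=\begin{pmatrix}\alpha&\beta\\c&d\end{pmatrix}$, with entries embedded by the relevant $\tau$, put
$$j_n(\gamma,Z)=(cZ+d)^n(\det\gamma)^{\frac{w-n}2},\qquad \nu(\gamma,Z)=\frac{(cZ+d)^2}{\det\gamma},\qquad \nu_\infty(\gamma,z)=\frac{(\alpha+\beta/z)^2}{\det\gamma}.$$
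"Functions with factor $j$" carry the right action $(\phi|\gamma)(Z,x)=j\cdot\phi(\gamma Z,\gamma x)$. Here $x\in X_\infty$, and $Z$ is an auxiliary variable. In this way they define sheaves on $X$.

Let $V$ be the tensor product, over $\tau\in J$, of the spaces of polynomials of degree at most $k_\tau-2$ with factor $j_{k_\tau-2}$. For $V$-valued functions, the action on $V$ is understood.

The automorphic bundle $\omega$ of weight $(k,w)$ is $z^*\mathcal O(1,\dots,1)\otimes V$. In coordinates, it consists of $V$-valued functions with factor $\prod_Tj_1(\gamma,z_\tau)$. The group $G_L$ acts on its $L$-rational sections by $\chi^{c_0}$, for a fixed integer $c_0$. By Jacquet–Langlands, $H^0(X,\omega)=\bigoplus\pi^K$, where $\pi$ runs over the eigenforms of weight $(k,w)$.

Let $\omega(-2)$ be the bundle with factor $\prod_T j_{-1}(\gamma,z_\tau)$, and let $\kappa$ be the cup product of the $\kappa_\tau$. We choose signs so that $\kappa_\tau$ is represented on $z_\tau\neq\infty$ by the cocycle $\gamma\mapsto c/(cz_\tau+d)$. By (G3) and [Sc2, Prop. 3.23], every affinoid open $Y\subset X$ satisfies
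$$\cup\,\kappa:H^0(Y,\omega)\xrightarrow{\ \sim\ }H^r(Y,\omega(-2)),\qquad H^{r+1}(Y,\omega(-2))=0.\tag{2.1}$$

### 2.2. Regions and levels

Let $D(s)=\{|z_\tau|\le s\text{ for all }\tau\}$. All radii will be powers of $|p|$. For $S\subset T$ put
$$W_S=\{|z_\tau|\ge R\ (\tau\in S),\quad |z_\tau|\le|p|^{-1}\ (\tau\notin S)\},\qquad \partial_\tau W_S=W_S\cap\{|z_\tau|=R\}.$$
Scaling by powers of $p$ shows that every $D(s)$ is small, and that all the $W_S$ are small once $R$ is large. Fix such an $R\ge|p|^{-1}$, and put $R'=R/|p|$.

Choose $m$ with $|p^m|R'\le|p|$. For $v\in\mathcal P$, take $K_v$ to be the group of matrices congruent to $\begin{pmatrix}1&*\\0&1\end{pmatrix}$ modulo $p^m$. Let $\Delta_v$ be the monoid of integral matrices with nonzero determinant and $(c,d)\equiv(0,1)\bmod p^m$. Then $K_p$ preserves $W_S$, and $\Delta_v$ preserves $D(s)$ for $1\le s\le R'$.

For $0\ne t\in\mathcal O_v$, let $U_{v,t}=[K_v\,\mathrm{diag}(t,1)K_v]$, and let $U=\prod_{v\in\mathcal P}U_{v,p}$. The finite slope eigencharacters $t\mapsto U_{v,t}$ on $\pi^K$ are refinements of $\pi_v$, and all refinements occur once $m$ is large. The coset representatives of $U$ act by $z_\tau\mapsto pz_\tau/(cz_\tau+1)$ with $p^m\mid c$.

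**Lemma 2.1.**

(a) *Let $\emptyset\ne\Omega'\subset\Omega$ be $K_p$-stable open subsets of $\mathcal F\ell$, with $\Omega$ connected. Then $H^0(X(\Omega),\omega)\to H^0(X(\Omega'),\omega)$ is injective.*

(b) *The map $H^0(X(W_\tau),\omega)\to H^0(X(\partial_\tau W_\tau),\omega)$ has closed image.*

(c) *If $|S|\ge2$, every section of $\omega$ on $X(\bigcup_{\tau\in S}\partial_\tau W_S)$ extends to $X(W_S)$.*

*Proof.* Let $W$ be a small rational subset of a product of closed discs, and fix finitely many rational subsets $W_i\subset W$. Choose power-bounded functions $g_j$ whose reductions generate the reduction of $\mathcal O(W)$. Approximate the coordinates of $z$ closely by functions of some finite level $K'$, normal in $K$. This gives a morphism $q:X_{K'}(W)\to W$ with $q^{-1}(W_i)=X_{K'}(W_i)$ and $|q^*g_j-z^*g_j|\le|p|$.

We claim that $q$ is finite. Take a continuous valuation of $\mathcal O(X_{K'}(W))$ that is at most $1$ on $\mathcal O_C$ and on the $q^*g_j$. Since $X_{K'}$ is proper, it defines a point in the closure of $X_{K'}(W)$. Any lift of this point to $X_\infty$ satisfies $|z^*g_j|\le1$, so the point lies in $X_{K'}(W)$. Hence the reduction of $q$ is integral, and $q$ is finite [BGR, §6.3.5]. It is flat, because both spaces are smooth of dimension $r$.

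Thus $q_*\omega$ is a finite projective $\mathcal O(W)$-module. Part (a) follows by chaining connected small affinoids. The set $W_S$ is a polydisc, and Laurent expansions prove the analogues of (b) and (c) for its structure sheaf. These statements pass to projective modules, and then to $K/K'$-invariants. ∎

### 2.3. Varying the weight

Let $\Lambda=L\langle a_\tau/p^N:\tau\in T\rangle$, with $N$ large, and let $\mathfrak a=(a_\tau)_{\tau\in T}$. "Shrinking" means increasing $N$. Powers are defined by $u^{a}=\exp(a\log u)$, with $\log p=0$. The point $a$ represents the weight $(k+a,w)$, so the weights at $J$ stay fixed.

**Lemma 2.2.** *Let $W$ be a small $K_p$-stable affinoid over $L$ on which $|z_\tau|\le R'$. After shrinking, there is a unit $E_\tau\in\mathcal O(X_\infty(W))\widehat\otimes\Lambda$, invariant for the factor $\nu(\gamma,z_\tau)^{a_\tau/2}$, such that*
$$E_\tau\equiv1 \bmod a_\tau,\qquad \sigma E_\tau=\chi(\sigma)^{-a_\tau/2}E_\tau\quad(\sigma\in G_L).$$
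*If instead $|z_\tau|\ge|p|^{-1}$ on $W$, there is a unit $E_\tau^\infty$ with the same properties for the factor $\nu_\infty^{a_\tau/2}$.*

*Proof.* The bundle $\mathcal O_\tau(2)$ is generated on $W$ by $1$ in the first case and by $z_\tau^2$ in the second. These generators transform by $\nu$ and $\nu_\infty$. Approximate the generator by a finite level section of the corresponding automorphic bundle. After enlarging $L$, we may take this section to be $L$-rational.

The ratio $u$ of the section to the generator is close to $1$, and $\sigma u=\chi(\sigma)^{-1}u$ by (G1). So $u^{a_\tau/2}$ has the required properties for an open subgroup of $K_p$. Average it over $K_p$. The average is $1$ modulo $a_\tau$, hence a unit after shrinking. ∎

Let $\omega_\Lambda$ be the sheaf on $X(D(R'))$ of $V\otimes\Lambda$-valued functions with factor $\prod_Tj_1(\gamma,z_\tau)\nu(\gamma,z_\tau)^{a_\tau/2}$. Multiplication by $\prod E_\tau$ identifies $\omega\widehat\otimes\Lambda$ with $\omega_\Lambda$. In particular, (2.1) holds for $\omega_\Lambda$.

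We will use the following identity, valid for $\gamma\in K_p$, $|Z|\le1$ and $|z|\ge|p|^{-1}$:
$$(1-\gamma Z/\gamma z)^{a}=(1-Z/z)^{a}\,\nu(\gamma,Z)^{-a/2}\,\nu_\infty(\gamma,z)^{-a/2}.\tag{2.2}$$
It follows from $\gamma Z-\gamma z=\det\gamma\cdot(Z-z)/((cZ+d)(cz+d))$.

## 3. The partial eigenvariety

### 3.1. The Eichler–Shimura map

For $1\le s\le R'$, let $A(s)$ be the module of $V\otimes\Lambda$-valued analytic functions of $(Z_\tau)\in D(s)$, with factor $\prod_Tj_{-1}(\gamma,Z_\tau)\nu(\gamma,Z_\tau)^{a_\tau/2}$. Put $\mathcal A(s)=A(s)\widehat\otimes\widehat{\mathcal O}$.

Restrict a class to $X(D(s))$, set $Z_\tau=z_\tau$, and apply (2.1). This defines a Hecke- and $G_L$-equivariant map
$$\mathrm{ES}:H^r(X,\mathcal A(s))\longrightarrow H^0(X(D(s)),\omega_\Lambda).$$

The operator $U$ improves the radius, both on $A(s)$ and on forms. Fix $h\in\mathbb Q$. By [Bu] and [Ha, §§2–3], after shrinking there are slope decompositions, and the modules
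$$H=H^r_{\text{ét}}(X_{\overline{\mathbb Q}},A(s))^{\le h},\qquad \mathcal S=H^0(X(D(s)),\omega_\Lambda)^{\le h}$$
do not depend on $s$. The first is finite over $\Lambda$. The second is finite projective over $\Lambda_C=\Lambda\widehat\otimes C$ and commutes with specialization. Write $\mathcal S_0=\mathcal S/\mathfrak a\mathcal S$, and let $M$ be the torsion-free quotient of $H$.

Apply the primitive comparison theorem [Sc1] to the finite submodules of the unit ball of $A(s)$ modulo $p^n$, and pass to the limit. This identifies $H^r(X,\mathcal A(s))$ with Betti cohomology with coefficients in $A(s)\widehat\otimes C$. Its slope $\le h$ part is therefore $H\otimes_\Lambda\Lambda_C$, equivariantly for $G_L$. We obtain
$$\mathrm{ES}:M\otimes_\Lambda\Lambda_C\to\mathcal S.$$

### 3.2. Three classes in each direction

Let $D=\{|z_\tau|\le R_\tau\}$, where each $R_\tau$ is $|p|^{-1}$ or $R$. Put $\partial_\tau D=D\cap\{|z_\tau|=R_\tau\}$. Fix $\tau$, and drop it from $a,z,Z$.

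Let $\mathcal F_\tau$ be the sheaf on $X(D)$ of $\Lambda\widehat\otimes\widehat{\mathcal O}$-valued analytic functions on $|Z|\le1$ with factor
$$\frac{j_{-1}(\gamma,Z)\,\nu(\gamma,Z)^{a/2}}{j_1(\gamma,z)\,\nu(\gamma,z)^{a/2}}.$$
Let $H^1_\tau$ denote cohomology with support in the closed set $|z_\tau|<R_\tau$. It classifies torsors on $X(D)$ with a trivialization on $X(\partial_\tau D)$. So a section $\eta$ over $X_\infty(\partial_\tau D)$ defines a class $[\eta]\in H^1_\tau$, once we extend $\gamma\mapsto\eta|\gamma-\eta$ to a continuous cocycle over $X_\infty(D)$. For invariant $\eta$ we take the zero cocycle.

On $\partial_\tau D$ put
$$\xi=\frac1{Z-z},\qquad \epsilon=\frac{(1-Z/z)^a}{E_\tau E_\tau^\infty}.$$
A direct computation gives
$$\xi|\gamma-\xi=\frac1{Z-z}\left(\Big(1+\frac{c(Z-z)}{cz+d}\Big)^{a}-1\right).\tag{3.1}$$
The right side is analytic on all of $D$ and is divisible by $a$. By (2.2), $\epsilon\xi$ is invariant. Also $\epsilon\equiv1\bmod a$. We therefore have three classes in $H^1_\tau(X(D),\mathcal F_\tau)$:
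$$\delta_\tau=[\xi],\qquad \iota_\tau=[\epsilon\xi],\qquad \mu_\tau=[(1-\epsilon)\xi/a].$$
For $\sigma\in G_L$, they satisfy
$$a_\tau\mu_\tau=\delta_\tau-\iota_\tau,\qquad \sigma\delta_\tau=\delta_\tau,\qquad \sigma\iota_\tau=\chi(\sigma)^{a_\tau}\iota_\tau.\tag{3.2}$$

Write $\delta_S,\iota_S,\mu_S$ for cup products over $\tau\in S$. In all products, the factors are arranged in one fixed order on $T$.

Multiply a form $\Phi\in H^0(X(D),\omega_\Lambda)$ by one class for each $\tau$. The result has coefficients in $\mathcal A(1)$ and is supported on $\{|z_\tau|<R_\tau\text{ for all }\tau\}$. This set is closed in $X$. By excision we obtain a class in $H^r(X,\mathcal A(1))$.

**Proposition 3.1.** *We have $\mathrm{ES}(\Phi\mu_T)=\Phi|_{X(D(1))}$. Hence $M\otimes_\Lambda\Lambda_C\to\mathcal S$ is surjective.*

*Proof.* Divide (3.1) by $a$ and set $Z=z$. The result is $c/(cz+d)$, which represents $\kappa_\tau$. This proves the formula. Every element of $\mathcal S$ extends to $X(D)$, and ES respects slope decompositions, so surjectivity follows. ∎

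### 3.3. Classical points

Let $\mathbb T\subset\mathrm{End}_\Lambda(M)$ be generated by the Hecke operators at good primes and by the $U_{v,t}$, $v\in\mathcal P$. It is finite and torsion-free over $\Lambda$. By Proposition 3.1 it acts on $\mathcal S$.

If $a\in(2p^N\mathbb Z_{>0})^T$, the polynomials of degree less than $a_\tau$ in each $Z_\tau$ form the algebraic representation $V_{k+a}$ of $K_p$. On the quotient of $A(1)_a$ by $V_{k+a}$, the norm of $U$ is at most a constant times $|p|^{\min a_\tau}$. Suppose that all the $a_\tau$ are large and that $a$ avoids a suitable proper analytic subset. Then
$$M_a=H^r(X_{\overline{\mathbb Q}},V_{k+a})^{\le h}.$$
Call such weights *good*. They are Zariski dense in every polydisc about $0$.

The algebra $\mathbb T$ acts semisimply on these $M_a$. Indeed, $U_{v,t}$ can fail to be semisimple only when the two refinements coincide, and the slope is then at least $\frac12\min a_\tau$. So $\mathbb T$ is reduced and has a dense set of classical points. It therefore carries a two-dimensional pseudocharacter of $G_F$ [BeC, §7.5]. Let $\rho_x$ be the semisimple representation at a point $x$.

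**Proposition 3.2.**

(a) *For every point $x$ above $a=0$, the representation $\rho_x$ is $J$-classical of finite slope, with the $\pi_n$ of level $K$.*

(b) *Conversely, let $\rho$ be semisimple and $J$-classical of finite slope and weight $(k,w)$, with the $\pi_n$ of tame level $K^p$. Then $\rho=\rho_x$ for such a point, for suitable $K_p$ and $h$.*

(c) *For suitable $K$ and $h$, every eigenform of weight $(k,w)$ with a refinement at each $v\in\mathcal P$ defines such a point.*

*Proof.* (a) Every component of $\operatorname{Sp}\mathbb T$ is finite and surjective over weight space. So points of good weight accumulate at $x$.

(b) Restriction of classical forms is injective, by Lemma 2.1(a), whose proof applies in every weight. Thus, for large $n$, the refined $\pi_n$ give eigenvectors in specializations of $\mathcal S$, and hence points of $\operatorname{Sp}\mathbb T$. Since $\mathbb T$ is finite over $\Lambda$, a subsequence converges to a point above $0$.

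(c) The eigenform gives an eigenvector in $\mathcal S_0$. ∎

In particular, every finite slope eigenform of weight $(k,w)$ lies in an $r$-dimensional family with fixed weights at $J$. This settles, for such forms on $X$, the analogue of a deformation question raised in [DH].

## 4. The Galois action

Fix a point $x$ above $0$ with $\rho_x$ irreducible. Shrink, and replace $\mathbb T,M,\mathcal S$ by direct factors, so that $x$ is $L$-rational and is the only point above $0$. We may also assume that the pseudocharacter comes from a free $\mathbb T$-module $P$ of rank two [BeC].

For $\tau\in J$, set $a_\tau=k_\tau-1$; sums and products involving the $a_\tau$ will still run over $T$. We call $\rho$ *de Rham at $\tau\mid v$* if $(\rho\otimes_{F_v,\tau}B_{\rm dR})^{G_v}$ has dimension two. Let $\mathcal R(\Psi)$ denote the rank one $(\varphi,\Gamma)$-module attached to a character $\Psi$.

For $v\in\mathcal P$, define $\Psi_v:F_v^\times\to\mathbb T^\times$ by
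$$\Psi_v(t)=U_{v,t}\prod_{\tau\mid v}\tau(t)^{-h_\tau}\prod_{\tau\mid v,\ \tau\in T}\exp\big(\tfrac12a_\tau\log\tau(t)\big).$$

**Lemma 4.1.**

(a) *The Sen operator of $P$ at $\tau$ is $-\frac{w+1}2+\theta_\tau$, where $\theta_\tau$ has trace zero and $\theta_\tau^2=a_\tau^2/4$.*

(b) *The representation $\rho_x$ is de Rham at every $\tau\in J$. It is de Rham at $\tau\in T$ if and only if $\theta_\tau(x)=0$.*

(c) *There is a nonzero map $\mathcal R(\Psi_{v,x})\to D_{\rm rig}(\rho_x|_{G_v})$.*

(d) *Suppose that $\rho_x$ is not scalar at $v$, and let $\tau\in T$ with $\tau\mid v$. After shrinking, the Sen module of $P$ at $\tau$ contains a vector $e$, nonzero at $x$, with $\theta_\tau e=\frac12a_\tau e$.*

*Proof.* Part (a) holds at the dense set of classical points.

Being de Rham at $\tau$ with prescribed weights is a Zariski closed condition ([Sh]; see also [Di]). This gives the first half of (b). For the second half, when the two Sen weights are the same integer, being de Rham at $\tau$ is equivalent to having a scalar Sen operator.

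The cohomology of $D_{\rm rig}(P|_{G_v})(\Psi_v^{-1})$ is computed by a perfect complex in degrees $[0,2]$ that commutes with base change [KPX, §4.4]. At a classical point, the refinement gives a nonzero element of $H^0$. Semicontinuity proves (c).

If $H^0$ has dimension at least two at $x$, then $D_{\rm rig}(\rho_x|_{G_v})(\Psi_{v,x}^{-1})$ is crystalline with trivial Frobenius. As $\Psi_{v,x}$ is locally algebraic, $\rho_x$ is then scalar at $v$. So in (d), $H^0$ has dimension one near $x$. Since $\mathbb T$ is reduced, it is a line bundle there and commutes with base change. Hence the map in (c) extends to the family.

At $x$, the saturation of its image is $\mathcal R(\Psi_{v,x}\prod_{\tau'\mid v}\tau'^{-n_{\tau'}})$ with $n_{\tau'}\ge0$ [KPX, §6.2]. Both Sen weights of $\rho_x$ at $\tau$ equal that of $\Psi_{v,x}$, so $n_\tau=0$. Therefore the induced map on Sen modules at $\tau$ is nonzero at $x$. Let $e$ be the image of a generator. ∎

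Now assume that $\rho_x$ is *strongly irreducible*, that is, irreducible on every open subgroup. This is equivalent to the irreducibility of $\mathrm{Sym}^6\rho_x$. After shrinking, it holds at every point of $\operatorname{Sp}\mathbb T$. Let $P^\tau$ be the representation of $G_{\tau F}$ obtained from $P$ by transport of structure.

We use the description of classical cohomology due to Langlands and Reimann ([Re]; see also [Nek]). The $\pi$-isotypic part of $H^r(X_{\overline{\mathbb Q}},V_{k+a})$ is $\pi^K$ tensored with a Galois representation of dimension $2^r$. On an open subgroup $\Gamma\subset G_{\mathbb Q}$ depending only on $K$, this representation has the same semisimplification as a fixed Tate twist of $\bigotimes_{\tau\in T}\rho_\pi^\tau$.

Let $Q$ be the same twist of $\bigotimes_{\tau\in T}P^\tau$, the tensor product being over $\mathbb T$. We may assume that $G_L\subset\Gamma$.

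**Lemma 4.2.** *After shrinking, the $\Lambda$-reflexive hull $M^{**}$ is isomorphic as a $\mathbb T[\Gamma]$-module to $Q\otimes_{\mathbb T}M_0$, where $\Gamma$ acts trivially on $M_0$.*

*Proof.* Suppose that $Q_y$ is not absolutely irreducible at a point $y$. By Goursat's lemma for products of $\mathfrak{sl}_2$, there are $\tau\ne\tau'$ in $T$ such that $\mathrm{ad}^0\rho_y^\tau\cong\mathrm{ad}^0\rho_y^{\tau'}$ on an open subgroup. Conjugate by $g\in G_{\mathbb Q}$ and compare Sen weights. This gives
$$a_{g\tau}(y)=\pm a_{g\tau'}(y)\qquad\text{for all }g\in G_{\mathbb Q}.$$
After shrinking, the $a_\tau$ with $\tau\in T$ are smaller in absolute value than those with $\tau\in J$. So $g\tau\in T$ if and only if $g\tau'\in T$. Since $G_{\mathbb Q}$ is transitive on embeddings, every coordinate of $a(y)$ equals another one up to sign. Thus $a(y)$ lies in a finite union of linear subspaces of codimension at least $\lceil r/2\rceil\ge2$.

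Let $\mathcal B$ be the image of $\mathbb T[\Gamma]$ in $\mathrm{End}_{\mathbb T}(Q)$. At a good weight outside these subspaces, $M_a$ is a direct sum of representations $Q_y$. As $M$ is torsion-free, $\mathbb T[\Gamma]$ acts on $M$ through $\mathcal B$.

By Burnside's theorem and the codimension bound, $\mathcal B_{\mathfrak p}=\mathrm{End}_{\mathbb T}(Q)_{\mathfrak p}$ for each prime $\mathfrak p\subset\Lambda$ of height at most one. Hence $\mathrm{End}_{\mathbb T}(Q)$ acts on $M^{**}=\bigcap_{\operatorname{ht}\mathfrak p=1}M_{\mathfrak p}$. Morita equivalence finishes the proof. ∎

## 5. The Sen operator and analytic continuation

An element $f\in\mathcal S_0$ is a section of $\omega$ on $X(D(R'))$. We say that $f$ *extends in the direction $\tau$* if its restriction to $X(\partial_\tau W_\tau)$ extends to $X(W_\tau)$.

**Theorem 5.1.** *Let $\rho_x$ be strongly irreducible and not scalar at $v$, and let $\tau\in T$ with $\tau\mid v$. Let $f\in\mathcal S_0$ be a nonzero eigenform with eigensystem $x$. Then $f$ extends in the direction $\tau$ if and only if $\theta_\tau(x)=0$.*

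Throughout the proof, $T'=T\smallsetminus\{\tau\}$, and $a,z,Z$ mean $a_\tau,z_\tau,Z_\tau$. In §3.2 we take $R_\tau=R$, and $R_{\tau'}=|p|^{-1}$ for $\tau'\in T'$. Then $\partial:=\partial_\tau D=D\cap W_\tau$.

Use Lemma 2.2 to choose $E_\tau^\infty$ and $E'_{\tau'}$, for $\tau'\in T'$, on all of $W_\tau$. On $W_\tau$ put
$$\Xi=(1-Z/z)^a\,(E_\tau^\infty)^{-1}\prod_{\tau'\in T'}E'_{\tau'}.$$

### Step 1: linear algebra

Let $\widehat\Lambda=C[[(a_{\tau'})_{\tau'\in T}]]$. Let $\widehat M,\widehat{\mathcal S},\widehat P^\tau,\widehat{\mathbb T}$ be the base changes of $M^{**},\mathcal S,P^\tau,\mathbb T$ to $\widehat\Lambda$. By flatness, $\widehat M$ is the reflexive hull of $M\otimes\widehat\Lambda$. So any linear map from $M\otimes\widehat\Lambda$ to a finite free module extends uniquely to $\widehat M$. In particular we have a surjection $\mathrm{ES}:\widehat M\to\widehat{\mathcal S}$.

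By Lemma 4.2, the $\theta_{\tau'}$ act on $\widehat M$ and commute. The Sen operator $\Theta$ of $\widehat M$ is their sum plus a constant $c_1$. Over $\operatorname{Frac}\widehat\Lambda$, the module $\widehat M$ splits into $2^r$ summands $M_S$, $S\subset T$, of equal dimension. On $M_S$, the operator $\theta_{\tau'}$ is $+a_{\tau'}/2$ for $\tau'\in S$ and $-a_{\tau'}/2$ otherwise. Thus $\Theta$ acts on $M_S$ by
$$\lambda_S=c_1+\tfrac12\sum_{\tau'\in S}a_{\tau'}-\tfrac12\sum_{\tau'\in T\smallsetminus S}a_{\tau'}.$$

The $\lambda_S$ are distinct. Apply functoriality of the Sen operator to the finite-dimensional spaces $\widehat M/\mathfrak a^n$. This gives the following principle.

(∗) *A vector on which $G_L$ acts by $\chi^{\lambda_S}$ lies in $M_S$. An equivariant linear map $\widehat M\to\widehat\Lambda(\chi^{\lambda})$ kills every $M_S$ with $\lambda_S\ne\lambda$.*

Divide by $\prod E_{\tau'}$ and apply continuous $L$-rational linear forms on sections of $\omega$. This gives a separating family of equivariant maps $\widehat{\mathcal S}\to\widehat\Lambda(\chi^{c_0-\frac12\sum a_{\tau'}})$. Hence $c_1=c_0$, and ES kills $M_S$ for $S\neq\emptyset$.

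At a good weight, $\dim M_a$ is $2^r$ times the dimension of the corresponding space of holomorphic forms. These forms inject into $\mathcal S_a$. So $\operatorname{rank}\mathcal S\ge\dim M_\emptyset$. Since ES is surjective, it is injective on $M_\emptyset$.

Let $\overline M$ be the image of $\widehat M$ in $M_\emptyset\oplus M_{\{\tau\}}$. This projection involves only the $\theta_{\tau'}$ with $\tau'\in T'$, so it commutes with $\mathrm{End}(\widehat P^\tau)$. Therefore $\overline M=\widehat P^\tau\otimes_{\widehat{\mathbb T}}\mathcal N$ for a torsion-free module $\mathcal N$.

Complete the vector $e$ of Lemma 4.1(d) to a basis $e,e'$ of $\widehat P^\tau$, and put $\vartheta=\theta_\tau+a/2$. Then, for some $\mathbf n\in\widehat{\mathbb T}$,
$$\vartheta e=ae,\qquad \vartheta e'=\mathbf n e.\tag{5.1}$$
The condition $\theta_\tau(x)=0$ is equivalent to $\mathbf n(x)=0$.

The operator $\vartheta$ is $0$ on $M_\emptyset$ and $a$ on $M_{\{\tau\}}$. By (5.1), $\overline M\cap M_{\{\tau\}}=e\otimes\mathcal N$. This is the kernel of ES on $\overline M$, so we have a $\widehat{\mathbb T}$-linear isomorphism
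$$\mathcal N\xrightarrow{\ \sim\ }\widehat{\mathcal S},\qquad u\mapsto\mathrm{ES}(e'\otimes u).\tag{5.2}$$

### Step 2: if $f$ extends, then $\mathbf n(x)=0$

The eigenforms that extend form a $G_L$-stable subspace of $\mathcal S_0$. So we may take $f$ to be $L$-rational. Put $\Phi=f\prod_{\tau'\in T}E_{\tau'}$ on $X(D)$.

For a class in $H^r(X,\mathcal A(1))$, let $\langle\cdot\rangle$ denote the image in $\overline M$ of its slope $\le h$ component. Put $\mathbf m=\langle\Phi\mu_T\rangle$. By Proposition 3.1, $\mathrm{ES}(\mathbf m)\equiv f\bmod\mathfrak a$. We will show that
$$\vartheta\mathbf m\in\mathfrak a\overline M.\tag{5.3}$$

Let $b=\prod_{\tau'\in T'}a_{\tau'}$. By (3.2), $G_L$ acts on $\Phi\iota_S\delta_{T\smallsetminus S}$ by $\chi^{\lambda_S}$. By (∗), only $S=\emptyset$ and $S=\{\tau\}$ survive in $\overline M$. Hence $ab\,\mathbf m=\langle\Phi\delta_T\rangle-\langle\Phi\iota_\tau\delta_{T'}\rangle$. Apply $\vartheta$ and cancel $a$ to get
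$$b\,\vartheta\mathbf m=-\langle\Phi\iota_\tau\delta_{T'}\rangle.\tag{5.4}$$

The class $\Phi\iota_\tau$ is $[\eta]$, where $\eta$ is the invariant section over $\partial$ given by
$$\eta=\eta_0\prod_{\tau'\in T'}\frac{E_{\tau'}}{E'_{\tau'}},\qquad \eta_0=\frac{f\,\Xi}{Z-z}.$$
Since $f$ extends, $\eta_0$ is an invariant section on all of $X(W_\tau)$. It is regular at $z=\infty$, because $f/z$ and $z/(Z-z)$ are.

Let $\Omega=D\cup W_\tau$, the product of $\mathbb P^1$ with the discs indexed by $T'$. The class $[\eta_0]$ is the boundary of a section on the complement $X(W_\tau)$ of its support in $X(\Omega)$. It therefore vanishes in $H^1(X(\Omega),-)$. The class $\delta_{T'}$ is defined on all of $X(\Omega)$, because $\xi$ and (3.1) for $\tau'$ involve only $z_{\tau'}$. Its support $\{|z_{\tau'}|<|p|^{-1}\text{ for all }\tau'\in T'\}$ is closed in $X$. It follows that $[\eta_0]\delta_{T'}=0$ in $H^r(X,\mathcal A(1))$.

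Each ratio $E_{\tau'}/E'_{\tau'}$ is invariant under $K_p$ and $G_L$, and is $1$ modulo $a_{\tau'}$. Telescoping gives
$$\eta-\eta_0=\sum_{\tau'\in T'}a_{\tau'}\eta_{\tau'},$$
where each $\eta_{\tau'}$ is an invariant section over $\partial$ on which $G_L$ acts by $\chi^{\lambda_{\{\tau\}}}$. By (3.2) and (∗) again, $\langle[\eta_{\tau'}]\delta_{T'}\rangle=b\,\langle[\eta_{\tau'}]\mu_{T'}\rangle$. Substitute in (5.4) and cancel $b$:
$$\vartheta\mathbf m=-\sum_{\tau'\in T'}a_{\tau'}\langle[\eta_{\tau'}]\mu_{T'}\rangle.$$
This proves (5.3).

Write $\mathbf m=e\otimes u+e'\otimes u'$. By (5.1) and (5.3), $\mathbf n u'\in\mathfrak a\mathcal N$. Under (5.2), $u'$ reduces to $f$. So $\mathbf n(x)f=0$, and $\mathbf n(x)=0$.

### Step 3: a second Eichler–Shimura map

Let $\ell$ be a continuous $L$-rational linear form on $H^0(X(\partial),\omega)$ that kills $H^0(X(W_\tau),\omega)$. Define $\ell':\widehat{\mathcal S}\to\widehat\Lambda$ by restricting to $\partial$, dividing by $E_\tau\prod_{T'}E'_{\tau'}$, and applying $\ell$. We construct an equivariant map
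$$\mathrm{ES}_\ell:M\otimes\widehat\Lambda\to\widehat\Lambda(\chi^{\lambda_{\{\tau\}}})\qquad\text{with}\qquad\mathrm{ES}_\ell\equiv\ell'\circ\mathrm{ES}\pmod a.\tag{5.5}$$

Work modulo $\mathfrak a^n$, compatibly in $n$. Start with a class in $H^r(X,\mathcal A(R'))$. Restrict it to $X(W_\tau)$ and set $Z_{\tau'}=z_{\tau'}$ for $\tau'\in T'$. The result lies in $H^r(X(W_\tau),\mathcal G)$. Here $\mathcal G$ is the sheaf of functions $\phi(Z)$ on $|Z|\le R'$ with factor $j_{-1}(\gamma,Z)\nu(\gamma,Z)^{a/2}$. We suppress $V$ and the factors at $T'$, which do not change below.

Let $\mathcal G'$ be the sheaf of $z^*\mathcal O_\tau(-1)$-valued functions $\psi(Z)$ on $|Z|\le1$, with factor $j_{-1}(\gamma,z)\nu(\gamma,Z)^{a/2}$. Define
$$\mathcal D\psi=(Z-z)\frac{\partial\psi}{\partial Z}-a\psi.$$
The chain rule gives
$$\mathcal D(\psi|\gamma)=j_{-1}(\gamma,z)\,\frac{cz+d}{cZ+d}\,\nu(\gamma,Z)^{a/2}\,(\mathcal D\psi)\circ\gamma.$$
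Since $j_{-1}(\gamma,z)(cz+d)/(cZ+d)=j_{-1}(\gamma,Z)$, the operator $\mathcal D$ intertwines the two actions.

Let $\mathcal E\subset\mathcal G'\oplus\mathcal G$ consist of the pairs $(\psi,\phi)$ with $\mathcal D\psi=\phi$ on $|Z|\le1$. For each $\phi$, one solution is
$$\psi=-z^{-1}(1-Z/z)^a\int_0^Z(1-y/z)^{-a-1}\phi(y)\,dy.$$
This converges on $|Z|\le 1$, because the integrand converges on $|y|<R$. We get an exact sequence on $X(W_\tau)$:
$$0\to\mathcal L\to\mathcal E\to\mathcal G\to0,\qquad\mathcal L=\ker\mathcal D.$$
The kernel consists of the multiples of $(1-Z/z)^a$. By (2.2), $\mathcal L=\Xi\cdot(\omega(-2)\otimes\Lambda/\mathfrak a^n)$.

Over $\partial$ we have $|z|=R<R'$, so we can expand $\phi=\sum_{i\ge0}\phi_i(Z-z)^i$. Put
$$I\phi=-\phi_0+a\sum_{i\ge1}\frac{\phi_i}{i-a}(Z-z)^i.$$
In $\Lambda/\mathfrak a^n$, the norms of $(i-a)^{-1}$ grow at most polynomially in $i$. So this series converges on $|Z|\le R$. Clearly $\mathcal DI\phi=a\phi$.

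The map $I$ is $K_p$-equivariant. Indeed, $(I\phi)|\gamma-I(\phi|\gamma)$ is analytic on $|Z|\le R$ and killed by $\mathcal D$. It is therefore constant in $Z$ and killed by $a$, so it vanishes modulo $\mathfrak a^{n-1}$. Lifting $\phi$ and applying this with $n+1$ in place of $n$ proves equivariance.

Over $\partial$ we thus have a map
$$\varrho:\mathcal E\to\mathcal L,\qquad(\psi,\phi)\mapsto a\psi-I\phi.$$
On $\mathcal L$ it is multiplication by $a$. Modulo $a$, it is $(\psi,\phi)\mapsto\phi(z)$.

By the vanishing in (2.1), our class lifts to $H^r(X(W_\tau),\mathcal E)$. Restrict a lift to $\partial$, apply $\varrho$, and divide by $\Xi$. By (2.1), the result is an element of $H^0(X(\partial),\omega)\otimes\Lambda/\mathfrak a^n$. Changing the lift changes this element by a section that extends to $W_\tau$. So applying $\ell$ gives a well-defined value.

Passing to the limit over $n$ defines $\mathrm{ES}_\ell$. It kills torsion, because $\widehat\Lambda$ is a domain. Its Galois character is $\chi^{c_0}$ times that of $\Xi$, which is $\chi^{\lambda_{\{\tau\}}}$. The formula for $\varrho$ modulo $a$ gives the congruence in (5.5).

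### Step 4: if $\mathbf n(x)=0$, then $f$ extends

By (5.5), $\mathrm{ES}_\ell=\ell'\circ\mathrm{ES}+a\ell''$ for a $\widehat\Lambda$-valued linear form $\ell''$. All three forms extend to $\widehat M$. By (∗) they factor through $\overline M$, and $\mathrm{ES}_\ell$ kills $M_\emptyset$. For $\mathbf m\in\overline M$ we have $\mathrm{ES}(\vartheta\mathbf m)=0$, and so
$$a\,\mathrm{ES}_\ell(\mathbf m)=\mathrm{ES}_\ell(\vartheta\mathbf m)=a\,\ell''(\vartheta\mathbf m).$$

Choose $u\in\mathcal N$ that reduces to $f$ under (5.2), and put $\mathbf m=e'\otimes u$. Since $\mathbf n(x)=0$ and $f$ is an eigenform, $\mathbf nu\in\mathfrak a\mathcal N$. Hence
$$\mathrm{ES}_\ell(\mathbf m)=\ell''(e\otimes\mathbf nu)\in\mathfrak a\widehat\Lambda.$$
By (5.5), this says that $\ell(f)=0$. This holds for every $\ell$. By Lemma 2.1(b) and the Hahn–Banach theorem over $L$, $f$ extends in the direction $\tau$. This proves Theorem 5.1. ∎

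**Proposition 5.2.** *An eigenform $f\in\mathcal S_0$ that extends in every direction is the restriction of an eigenform in $H^0(X,\omega)$.*

*Proof.* Put $\Omega_S(s)=\{|z_\tau|\le s\text{ for }\tau\notin S\}$. We show by induction on $|S|$ that $f$ extends to $\Omega_S(R)$. Extensions are unique by Lemma 2.1(a).

It suffices to extend $f$ to $\Omega_S(|p|^{-1})$. Indeed, $U$ carries sections on $\Omega_S(s)$ to sections on $\Omega_S(s/|p|)$ for $s\le R$, and the $U$-eigenvalue of $f$ is nonzero.

For $|S|=1$, the required extension is the hypothesis. For $|S|\ge2$, by induction $f$ is defined on $\bigcup_{\tau\in S}\Omega_{S\smallsetminus\{\tau\}}(R)$. This set meets $W_S$ in $\bigcup_{\tau\in S}\partial_\tau W_S$, and together with $W_S$ it covers $\Omega_S(|p|^{-1})$. Lemma 2.1(c) gives the extension. Finally, $\Omega_T(R)=\mathcal F\ell$. ∎

**Corollary 5.3.** *Let $\rho$ be strongly irreducible, Hodge–Tate, and not scalar at any $v\in\mathcal P$. Suppose that it is $J$-classical of finite slope and weight $(k,w)$, with the $\pi_n$ of tame level $K^p$. Then $\rho\cong\rho_\pi$ for an eigenform $\pi$ of weight $(k,w)$ with $\pi^{K^p}\ne0$.*

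*Proof.* By Proposition 3.2(b), $\rho=\rho_x$. Classical points accumulate at $x$, so $x$ is in the support of $\mathcal S$. Hence $\mathcal S_0$ contains an eigenform with eigensystem $x$. For $\tau\in T$, the operator $\theta_\tau(x)$ is both nilpotent and semisimple, so it is zero. Apply Theorem 5.1 and Proposition 5.2. ∎

## 6. Proofs of Theorems A and B

We use solvable base change and descent along totally real extensions with prescribed completions at finitely many places. These extensions can be chosen linearly disjoint from any given finite extension [BLGGT, §A.2]. We always choose them so that the Galois representation stays irreducible. A biquadratic base change, split above $p$, makes $|J|$ and $[F:\mathbb Q]$ even and makes $r\ge4$.

An irreducible two-dimensional representation with two distinct Sen weights at some embedding has infinite projective image. It is therefore either strongly irreducible or induced from a quadratic extension.

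*Proof of Theorem A.* The cases $T=\emptyset$ and $J=\emptyset$ are known, so assume that $\pi$ has partial weight one.

Suppose first that $\pi_v$ is not supercuspidal. After a base change split at $v$, the assumptions of §2 hold and no component above $p$ is supercuspidal. By Proposition 3.2(c), $\pi$ with a choice of refinements gives a point $x$ and a classical eigenform $f\in\mathcal S_0$. Lemma 4.1(a) gives the Sen weights. If $\rho_\pi$ is induced, then $\pi$ is automorphically induced from an algebraic Hecke character, and the theorem follows from class field theory. So assume that $\rho_\pi$ is strongly irreducible.

If $\rho_\pi$ is scalar at $v$, it is de Rham there by definition. Otherwise Theorem 5.1 gives $\theta_\tau(x)=0$ for all $\tau\in T$ above $v$, since $f$ is classical. By Lemma 4.1(b), $\rho_\pi|_{G_v}$ is de Rham.

If $v\in\mathcal P$, Lemma 4.1(c) shows that the chosen refinement occurs in $\mathrm{WD}(\rho_\pi|_{G_v})$. If $v\notin\mathcal P$, take $K_v$ of the same shape as at $\mathcal P$, and adjoin the $U_{v,t}$ to $\mathbb T$. The reduced quotient of the resulting algebra is still finite and torsion-free over $\Lambda$, with dense classical points. The proof of Lemma 4.1(c) applies to it near the point defined by $f$, and gives the same conclusion. Since $\det\rho_\pi$ is determined by the central character, the two semisimplifications agree.

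Now suppose that $\pi_v$ is supercuspidal. The de Rham property and the weights follow by base change. Choose a finite Galois extension $E/F_v$ such that $W_E$ acts by scalars on $\mathrm{rec}(\pi_v)$. Realize $E$ as a completion of a totally real solvable Galois extension $F''/F$.

Let $\sigma\in W_{F_v}$, and let $F'\subset F''$ be the fixed field of its image in the decomposition group. Let $v'$ be the corresponding place of $F'$, so that $\sigma\in W_{F'_{v'}}$. Base change to $F''$, followed by cyclic descent, gives an eigenform $\pi'$ over $F'$ with $\rho_{\pi'}=\rho_\pi|_{G_{F'}}$. By Chebotarev, the same relation holds for the $l$-adic representations with $l\ne p$. Jarvis's theorem then gives
$$\mathrm{rec}(\pi'_{v'})^{\rm ss}=\mathrm{rec}(\pi_v)|_{W_{F'_{v'}}}.$$
The right side has cyclic projective image, so $\pi'_{v'}$ is not supercuspidal. By the first case, $\sigma$ has the same trace on $\mathrm{WD}(\rho_\pi|_{G_v})$ and on $\mathrm{rec}(\pi_v)$. As $\sigma$ is arbitrary, the semisimplifications agree.

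Finally, if $\pi_v$ is generic and not special, then $\mathrm{rec}(\pi_v)^{\rm ss}$ admits no nonzero monodromy operator. This gives the last sentence of the theorem. ∎

*Proof of Theorem B.* Necessity is Theorem A. For sufficiency, make a biquadratic base change split above $p$. This preserves the hypotheses, and the conclusion descends. If $\rho$ is now strongly irreducible, apply Corollary 5.3.

Otherwise $\rho$ is induced from a Hodge–Tate character of a quadratic extension. That character comes from an algebraic Hecke character. Since $J\neq\emptyset$, its weights are not all equal, so the extension is CM. Automorphic induction gives the required eigenform. ∎

## 7. Proof of Theorem C

The Hodge–Tate character $\det\rho$ has the same weight at all embeddings, because $F$ is totally real. So the Hodge–Tate weights of $\rho$ define a weight $(k,w)$ with $J\neq\emptyset$.

Fix a finite set of places containing those above $p$ and those where $\rho$ ramifies. Consider deformations of $\bar\rho$ that are unramified outside this set and have determinant $\det\rho$, together with deformations of the characters $\bar\psi_{1,v}$. Let $\mathscr R$ be their universal ring. Let $\mathscr G$ be the projective $\mathscr R$-scheme of tuples of lines, one for each $v\mid p$, on which $G_v$ acts by the universal character.

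Let $\operatorname{Spec}\mathscr R^{\rm ord}$ be the reduced closure of the image of $\mathscr G[1/p]$. Let $\Lambda^{\rm ord}$ be the Iwasawa algebra parametrizing the restrictions of the characters to $\prod_{v\mid p}\mathcal O_v^\times$. We use two known consequences of hypothesis 1.

* **(O1)** The ring $\mathscr R^{\rm ord}$ is finite over $\Lambda^{\rm ord}$.
* **(O2)** A characteristic zero point of $\mathscr R^{\rm ord}$ is modular if its characters are de Rham and $\mathrm{HT}_\tau(\psi_1)<\mathrm{HT}_\tau(\psi_2)$ for all $\tau$.

These are Geraghty's ordinary finiteness and lifting theorems [Ge], in the form given in [Th, §§8–10]. They are applied after a solvable CM base change and a twist. The ordinary modular lift they require is provided by [BLGG], and adequacy is automatic for $p\ge7$. Finiteness descends to $F$ by [BLGGT, Lemma 1.2.3].

By (O2) we may assume that $T\ne\emptyset$. Since $\psi_{1,v}\ne\psi_{2,v}$, the map $\mathscr G\to\operatorname{Spec}\mathscr R$ is a closed immersion near the point defined by $\rho$. The completed local ring of $\mathscr G$ there classifies deformations of $\rho$ with its stable lines. This problem is governed by the mapping fibre of
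$$R\Gamma(F,\mathrm{ad}^0\rho)\oplus\bigoplus_{v\mid p}R\Gamma(F_v,\mathfrak b_v^0)\longrightarrow\bigoplus_{v\mid p}R\Gamma(F_v,\mathrm{ad}^0\rho).$$
Here global cohomology has restricted ramification, and $\mathfrak b^0_v$ is the trace zero stabilizer of the line.

This complex has no $H^0$ or $H^3$, because $\mathrm{ad}^0\rho$ and $\mathrm{ad}^0\rho(1)$ have no global invariants. As $\rho$ is totally odd, the Euler characteristic formulas give
$$h^1-h^2=(2+2-3)[F:\mathbb Q]=[F:\mathbb Q].$$
So $\rho$ lies on a component of $\mathscr R^{\rm ord}[1/p]$ of dimension at least $[F:\mathbb Q]$.

The weight space of $\Lambda^{\rm ord}$ is smooth of that dimension. By (O1), our component is finite and surjective over a component of weight space. This map is therefore open on $\overline{\mathbb Q}_p$-points.

The weights $\psi_{1,v}|_{\mathcal O_v^\times}\cdot\prod_{\tau\in T,\ \tau\mid v}\tau^{\,n!}$ converge to the weight of $\rho$. So they lift to points $\rho_n$ converging to $\rho$. By (O2), $\rho_n=\rho_{\pi_n}$, where $\pi_n$ has weight $k_\tau$ at $\tau\in J$ and weight $1+2\cdot n!$ at $\tau\in T$.

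By (LG) in regular weight, the stable lines give refinements of slope zero, and the conductors above $p$ are bounded. Away from $p$ the conductors are bounded because the Swan conductors are those of $\bar\rho$. Thus $\rho$ is $J$-classical of finite slope.

Suppose that $\rho$ were scalar at $v$. Then $\psi_{1,v}$ and $\psi_{2,v}$ would have the same Weil–Deligne character, and hence the same sum of Hodge–Tate weights. By hypothesis 3, all their weights would agree. So $\psi_{1,v}=\psi_{2,v}$, which is excluded. Theorem B now applies. ∎

## 8. Proof of Theorem D

We follow Newton's strategy [Ne1, Ne2] of combining classicality with a $p$-adic form of Mazur's principle.

By [Ja1], it suffices to show that the monodromy operator is nonzero at a place $\mathfrak l\nmid p$ where $\pi$ is special. Such a $\pi$ is not dihedral, so $\rho=\rho_\pi$ is strongly irreducible. It is Hodge–Tate by Theorem A.

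**Reductions.** If $\pi_v$ is supercuspidal for some $v\in\mathcal P$, the projective image of $\mathrm{rec}(\pi_v)$ is a nontrivial finite solvable group. Make cyclic base changes along a composition series, stopping when this image has prime order. Take each of them to be split at the other places above $p$. After doing this at each such $v$, the form $\pi$ has refinements at $\mathcal P$. By Theorem A, $\rho$ is still not scalar there.

Make a further base change split above $p$. We may then assume that the hypotheses of §2 hold and that $[F:\mathbb Q]$ is even. We may also assume that $\pi$ is an unramified twist of Steinberg at two places $\mathfrak l_1,\mathfrak l_2$ above $\mathfrak l$.

By Corollary 5.3 and strong multiplicity one:

(†) *For $i=1,2$, there is no sequence $\pi_n$ for $\rho$ as in the Definition whose members are all unramified at $\mathfrak l_i$.*

By Proposition 3.2, there is a sequence with Iwahori level at both places. By (†), almost all of its members are special at both.

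**Shimura curves.** Take the quaternion algebra ramified at $\mathfrak l_2$ and at all real places but one. Let $Y_0$ and $Y$ be its Shimura curves with Iwahori level and maximal level at $\mathfrak l_1$, respectively, and with small level elsewhere.

Consider their cohomology with coefficients in $A(1)$. Take the slope $\le h$ part, and localize at $\mathfrak a$ and at the eigensystem of $\rho$. By strong approximation, the eigensystems in degrees $0$ and $2$ have reducible Galois representations, in every weight. So only $H^1$ survives. It is free over the local ring of $\Lambda$ and commutes with specialization. By the control argument of §3.3, it is nonzero exactly when $\rho$ is a limit of classical eigensystems of that level and of slope $\le h$.

Hence it is nonzero for $Y_0$, and by (†) it is zero for $Y$. Let $\mathcal H\ne0$ be the specialization at $a=0$ for $Y_0$. By the density of classical points, its Jordan–Hölder factors are all isomorphic to one twist of $\rho$.

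**Monodromy.** The curve $Y_0$ has a semistable model at $\mathfrak l_1$. Its special fibre consists of two copies of that of $Y$, meeting at the supersingular points [Ca, Ja2]. The coefficient system extends to this model, since $\mathfrak l_1\nmid p$.

Apply the vanishing cycle sequences modulo $p^n$, pass to the derived limit, and take slope $\le h$ parts. After localization, all terms coming from the two components vanish. What remains is
$$0\to\mathcal V\to\mathcal H\to\mathcal V(-1)\to0,$$
where $\mathcal V$ is the contribution of the supersingular points. By the Picard–Lefschetz formula, the monodromy operator $N$ maps the quotient isomorphically onto $\mathcal V$. So $N$ has rank $\frac12\dim\mathcal H$.

By [Ja1], the two Frobenius eigenvalues on $\rho$ at $\mathfrak l_1$ have ratio equal to the norm of $\mathfrak l_1$. So $\mathcal H=\mathcal H_1\oplus\mathcal H_2$ is a sum of two generalized eigenspaces of equal dimension, with $N\mathcal H_1=0$ and $N\mathcal H_2\subset\mathcal H_1$. By the rank computation, $N$ is injective on $\mathcal H_2$. An irreducible Galois subrepresentation of $\mathcal H$ is a twist of $\rho$, and it meets $\mathcal H_2$ in a line. Hence $N\ne0$ on $\rho$. ∎
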